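# The Burrows–Wheeler Transform in Place in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute and invert the Burrows–Wheeler transform (BWT) deterministically in n·polylog n time, overwriting the input and using only O(log n) further bits. The best previous in-place algorithms take quadratic time. Our algorithm recodes the symbols, and we show that this is unavoidable: an in-place algorithm that only compares and moves symbols needs Ω(n²/log⁴ n) comparisons. The same proof improves Yao's time–space lower bound for element distinctness from n^{2−O(1/√log n)} to Ω(n²/log³ n).

## 1. Introduction

Let T[0..n) be a text. Sort its n+1 suffixes T[i..], including the empty one. The BWT of T is the pair (L, q). Here L lists the symbols T[i−1], for i ≥ 1, in the sorted order of the suffixes, and q is the number of suffixes smaller than T. The pair determines T [BW94].

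We use a word RAM with Θ(log n)-bit words. The text occupies n cells of ℓ bits, where 1 ≤ ℓ = O(log n), and a cell may hold any ℓ-bit value. An algorithm is *in place* if it uses these cells and O(log n) further bits. Logarithms are binary, and Õ hides factors polylogarithmic in n.

### Previous results

Crochemore, Grossi, Kärkkäinen and Landau [CGKL15] introduced the in-place BWT problem in 2013 and solved it in O(n²) time in the comparison model. They also obtained time O((n²/k+n) log k) with O(kσ_k) extra words, where σ_k bounds the number of distinct symbols in a batch of k symbols. Inversion takes quadratic time in place on the RAM; see Köppl et al. [KHHS20].

The most recent improvement, by Köppl and I [KI26], saves a factor log log k in the trade-off, and up to log k on small alphabets. It remains quadratic with O(1) words. The only comparison lower bound we know of is Ω(n log n), inherited from sorting.

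Two questions were thus open. Is there a truly subquadratic in-place algorithm, even for binary texts? Is quadratic time necessary in the comparison model? We settle both up to polylogarithmic factors.

### New results

**Theorem 1.** The BWT can be computed and inverted in place, deterministically, in Õ(n) worst-case time.

**Theorem 2.** Consider a deterministic algorithm that overwrites T with its BWT, can only compare and move symbols, and has S ≥ log n bits of extra space. It makes Ω(n²/(S log³ n)) comparisons on all but a 1/n fraction of the orderings of n distinct symbols.

Section 5 defines this model. Taking S = O(log n) shows that the algorithm of [CGKL15] is optimal in it up to a factor O(log⁴ n).

**Theorem 3.** A deterministic comparison branching program for element distinctness with time t and space S satisfies tS = Ω(n²/log³ n).

Borodin et al. [BFMUW87] proved tS = Ω(n^{3/2}√log n) for this problem. The best bound we know of is Yao's tS ≥ n^{2−O(1/√log n)} [Yao94]. Sorting gives tS = O(n²) for log n ≤ S ≤ n/log n [PR98].

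We have not optimized the logarithmic factors. Those in Theorem 1 are large, and we make no claim of practicality.

### The approach

The BWT can be built by n rounds of rank queries and insertions. The obstacle is space. A random text cannot be compressed and the BWT is injective, so the array never has room for a conventional dynamic rank structure.

Our approach resembles the idea with which Munro, Nekrich and Vitter [MNV15] avoid such a structure when indexing document collections. They keep most of the data in compact structures that accept no insertions, and a small uncompressed part absorbs the updates. Pieces of geometrically growing sizes are rebuilt on overflow, following Bentley and Saxe [BS80].

Their scheme needs at least n/polylog n spare bits. Ours needs O(log n):

- The bulk of the data is kept in a fixed-length rank structure with O(log n) redundant bits (Section 2).
- Insertions are absorbed by a small set of uncompressed counters, whose overflows trigger rebuilds at geometric scales. The counters work from *arbitrary* initial values (Section 3).
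- The unread text can therefore serve as the counters. Running each batch forward, backward and forward again restores it (Section 4).

Borrowing full memory and then restoring it is the idea of catalytic computation [BCKLS14]. See [MSW26] for recent fast catalytic algorithms.

Throughout, we use the fact that an interval can be rotated in place, by three reversals, with a linear number of swaps.

## 2. Rank without spare space

**Lemma 4.** An array of M bits can be recoded, in the same M bits plus O(log M) further bits, to support reading a bit, writing a bit, and counting the ones in an interval. Each operation takes polylog M time. Recoding and decoding take M·polylog M time. All working memory is included in the O(log M) bits.

We use Pătraşcu's spill-over technique [Păt08]. Its dynamic versions [LLYZ23, KLZ25] rely on lookup tables, for which we have no room. We replace the tables by a calculation.

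Assume M ≥ 4. Put w = 8⌈log M⌉ and Q = 2^w ≥ M⁸. Let φ_μ(i) = binom(μ,i)/2^μ, which is zero for i outside [0,μ].

**Lemma 5.** Let 2 ≤ μ ≤ M be even, and let j, k be integers of magnitude O(M). In polylog M time and O(log M) bits we can compute nonnegative integers A_μ(j) and C_μ(k,j) with

$$\Big|A_\mu(j)-Q\sum_{i<j}\varphi_\mu(i)\Big|\le1,\qquad \Big|C_\mu(k,j)-Q^2\sum_{i<j}\varphi_\mu(i)\varphi_\mu(k-i)\Big|\le1.$$

*Proof.* Put γ = 2w, D = ⌈√(μγ)⌉ and P = 2D+1. Then P ≤ 5√(μγ) ≤ e^γ. Let ω = exp(2π√−1/P) and ψ(x) = φ_μ(x+μ/2). Fourier inversion modulo P gives

$$\sum_{y\equiv x\ (\mathrm{mod}\ P)}\psi(y)=\frac1P\sum_{|t|\le D}\cos^\mu(\pi t/P)\,\omega^{tx}.$$

For |x| ≤ D, let f(x) be the right side with the terms |t| > 4γ omitted. Let f(x) = 0 elsewhere.

By Hoeffding's inequality, ψ has mass at most 2e^{−2γ} outside [−D,D]. Since cos y ≤ exp(−y²/2) for |y| ≤ π/2, each omitted cosine power is at most exp(−π²t²/(50γ)) ≤ e^{−3γ}. Hence

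$$\|f-\psi\|_1\le 4e^{-2\gamma}+Pe^{-3\gamma}\le5e^{-2\gamma}.$$

Replacing ψ by f therefore changes either sum in the lemma by at most 15e^{−2γ} < 1/(4Q²).

After this replacement, each sum expands into O(γ²) geometric series Σ_x ω^{tx} over an interval. Such a series equals its length if P divides t. Otherwise it has a closed form with denominator ω^t−1, of modulus at least 1/P.

Evaluate the terms one at a time in fixed-point arithmetic. Use power series for π, sine and cosine, and repeated squaring for the μ-th powers. Rounding errors grow by a factor M^{O(1)}, so O(log M) bits give total error below 1/(4Q²). Finally scale by Q or Q², round to the nearest integer, and replace a negative result by zero. ∎

*Proof of Lemma 4.* Cut the array into chunks of w bits, leaving fewer than w final bits as they are. Group the chunks into perfect binary trees according to the binary expansion of their number.

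**Node states.** A node of height h covers μ = w2^h bits. Define

$$e_h=w8^h\le M^3,\qquad G_h(j)=A_\mu(j)+e_hj,\qquad K_h(j)=G_h(j+1)-G_h(j).$$

Then

$$Q\varphi_\mu(j)+e_h-2\ \le\ K_h(j)\ \le\ Q\varphi_\mu(j)+2e_h. \tag{1}$$

Each node has a *state* (k,s), where k is its number of ones and 0 ≤ s < K_h(k). At a leaf, s is the lexicographic rank of the chunk among the w-bit strings with k ones. This is in range by (1). Both ranking and unranking take O(w) evaluations of binomial coefficients below Q.

To combine two nodes of height h, write e = e_h, A = A_μ and φ = φ_μ, and set

$$F(k,j)=C_\mu(k,j)+2e\big(A(j)+A(k+1)-A(k+1-j)\big)+Qj.$$

Clearly F(k,0) ≥ 0. Since Q ≥ 4e²+8e+2, inequality (1) gives

$$\begin{aligned}F(k,j+1)-F(k,j)&\ge Q^2\varphi(j)\varphi(k-j)+2eQ\big(\varphi(j)+\varphi(k-j)\big)+Q-8e-2\\&\ge K_h(j)K_h(k-j).\end{aligned}\tag{2}$$

Since Σ_j φ(j)φ(k−j) = φ_{2μ}(k) and μ ≤ e, we also have

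$$F(k,\mu+1)\le Q\big(Q\varphi_{2\mu}(k)+4e+\mu+2\big)\le Q\,K_{h+1}(k). \tag{3}$$

Given child states (k₁,s₁) and (k₂,s₂), put

$$k=k_1+k_2,\qquad z=F(k,k_1)+s_1K_h(k_2)+s_2.$$

The parent stores the w-bit *word* z mod Q, and its state is (k, ⌊z/Q⌋). This state is in range by (2) and (3). By (2), the state and the word together determine both child states: find k₁ by binary search in F(k,·), then divide.

**Storage.** An internal node keeps its word in the first chunk of its right child. This uses every chunk of a tree except the first. The root state (k,s) is stored as the number

G_h(k)+s < G_h(μ+1) ≤ 2Q,

which is decoded by binary search. It occupies the first chunk and one extra bit. There are O(log M) trees, so there are O(log M) extra bits.

**Operations.** To read a bit or count the ones in a prefix, decode the roots and one root-to-leaf path.

To write a bit, compute the new leaf state and work upward. At each ancestor, obtain the state of the other child by decoding again from the old root. This uses only words that have not yet changed. Combine the two states and overwrite that ancestor's word. Overwrite the root code last. Only O(1) states are held at any time.

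To build the structure, add chunks from left to right and combine trees of equal height, as in a binary counter. To decode it, reverse these steps. ∎

## 3. A list whose counters start with arbitrary values

For a sequence X of length N and 0 ≤ p < N, let move_p(X) be the result of moving the last element of X to position p.

**Lemma 6.** Let 1 ≤ N ≤ n and H ≥ 0 satisfy β := N/2^H ≥ 8H. Let τ range over *all* bit strings of length 2^{H+1}−H−2. There are rearrangements E_τ of N-element sequences, and permutations U_p of the set of strings τ, such that the following can be done with O(log n) bits of workspace. The array is modified only by swaps.

- **(a)** Convert X to E_τ(X), or back, in Õ(N) time.
- **(b)** Apply U_p or its inverse to τ in Õ(1) time, without touching the array.
- **(c)** List the cells of E_τ(X) that hold a given prefix of X, as Õ(1) disjoint intervals, in Õ(1) time.
- **(d)** Perform Move(p), which takes (E_τ(X), τ) to (E_{U_pτ}(move_p(X)), U_pτ), or perform its inverse. Any k consecutive moves, or k consecutive inverse moves, take Õ(N+kβ) time.

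*Proof.* If H = 0, store X plainly and use rotations. Assume H ≥ 1.

**Sizes.** Take a perfect binary tree of height H. Read τ as one h-bit counter u_v for each node v of height h ≥ 1. The root has size N. A node v of size m_v gives its left and right children the sizes

$$a_v=\lfloor(m_v+u_v)/2\rfloor,\qquad b_v=m_v-a_v.$$

In this way every node represents an interval of X.

We will temporarily allow −2 ≤ u_v < 2^h. Even then, a child's size differs from m_v/2 by at most 2^h. The ratio of size to 2^{height} thus changes by at most 2 per level. Every node of height h therefore has size between ¾β2^h and (5/4)β2^h.

A node's name fits in a word. Its size and interval are recomputed when needed by walking down from the root, so we never keep a stack.

**Layout.** For a sequence Y, define B_b(Y) as follows. Cut Y into blocks whose lengths are the powers of two in the binary expansion of |Y|, longest first. Then rotate each block left by b. Rotated blocks are familiar from tiered vectors [GK99]; here they play the role of the memory adapters of [LLYZ23].

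At a leaf let E_v(X) = X. At an internal node let

$$E_v(X)=E_{\rm right}\big(X[a_v..)\big)\cdot B_{b_v}\big(E_{\rm left}(X[0..a_v))\big),$$

where the dot denotes concatenation. Let E_τ be the map at the root.

The positions of a child's encoding map into those of its parent by an injective piecewise translation with O(log N) pieces. Compose these maps up to the root, and call the result the *view* of the node. It can be evaluated in Õ(1) time, so a node's encoding can be treated as a contiguous array.

In each composition, a new breakpoint cuts at most one existing piece. A view therefore has O(log² N) pieces. We list them in order by translating a position upward while tracking the least distance to a breakpoint. A prefix of X consists of at most H whole subtrees and a prefix of one leaf. This proves (c). The cell of a single element is found in the same way.

To decode a subtree, process it level by level from the top, working in its view. At each node, undo the block rotations and exchange the two parts by a rotation. Encoding is the reverse. For height h, either takes Õ(β2^h) time. This proves (a).

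**The map U_p.** Follow the path to the leaf containing position p. Let R₁,…,R_r, from left to right, be the right children hanging off this path. For each R_i that is not a leaf:

- add 2 to its counter;
- add 1 to every counter strictly below it on its leftmost path;
- add 1 to every counter strictly below it on its rightmost path.

At height h, addition is modulo 2^h.

The search path for p depends only on the counters on that path, and none of them changes. The same path, and hence the same increments, can therefore be found from U_pτ. So U_p is a permutation, and (b) follows.

**Rotating one subtree.** Fix R = R_i. We show how to apply its counter increments while rotating its sequence right by one position. A leaf is simply rotated, so suppose R is internal.

First handle overflows. If a counter u at height h is about to wrap around, regard its value as u−2^h, which is at least −2. *Rebuild* the subtree of each topmost such node, by decoding it with the old values and encoding it with the adjusted ones. The adjusted and final values are computed on demand. The stored counters are overwritten only when R is finished.

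The increments now involve no wrapping, and they change the sizes as follows.

| Node v | m_v | u_v | a_v | b_v |
|---|---|---|---|---|
| R | same | +2 | +1 | −1 |
| below R, on its leftmost path | +1 | +1 | +1 | same |
| below R, on its rightmost path | −1 | +1 | same | −1 |

Every subtree hanging off these two paths keeps its size and its counters. We need two local operations, in which c is a single element.

- *Slide* turns c·B_b(Y) into B_{b−1}(Y)·c. It swaps c with the last element of each block in turn, using O(log N) swaps.
- *Merge* turns B_b(Y)·c into B_b(Yc). Let 2^j be the largest power of two dividing |Y|+1. Undo the rotations of the blocks shorter than 2^j, then rotate the last 2^j elements left by b. This uses O(2^j) swaps.

Let c be the last element of R's sequence. It lies at the end of the rightmost leaf.

Apply Slide at each internal node of the rightmost path, from the bottom up to R. The encodings of these nodes are prefixes of R's encoding, so R's view addresses them. By induction, after the Slide at a node below R, its old region holds its new encoding followed by c.

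Next apply Merge at each internal node of the leftmost path, from R downward, using the views given by the new sizes. By induction, after each Merge, the new view of the left child holds its old encoding followed by c. At the leftmost leaf, rotate c to the front. Now R holds the new encoding of its rotated sequence.

**Move(p).** Rotate right by one the part of p's leaf that starts at p. Do the same to each R_i, as above. These intervals partition [p,N). Then swap element p of the sequence with the first element of R₁, of R₂, …, of R_r, in this order. The net effect is to rotate X[p..N) right by one, which is move_p.

The procedure consists of loops of swaps and rotations whose parameters depend only on p and the counters. The old counters are computable from the new ones. So the procedure can be run backward at the same cost.

**Cost of k moves.** Slides, leaf rotations and final swaps cost Õ(β) per move.

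A counter of height h whose increments total I wraps at most 1+I/2^h times. Each wrap causes at most one rebuild, of cost Õ(β2^h). All increments together total O(kH²), and the sum of β2^h over all nodes is (H+1)N. So rebuilds cost Õ(N+kβ).

For merges, fix a node v of height h. Consider a period between rebuilds that contain v. During it, a_v increases by one with each Merge at v and does not otherwise change. Among g consecutive integers, at most 1+g/2^j are divisible by 2^j. Hence g merges in one period cost Õ(g+β2^h).

Charge the term β2^h to the rebuild that began the period. Summed over the nodes of the rebuilt subtree, this raises our bound for that rebuild by a factor O(H). The initial periods contribute Õ(N), and there are O(kH²) merges in all. This proves (d) for moves. A sequence of inverse moves is the reversal of a sequence of moves, so it obeys the same bound. ∎

## 4. Proof of Theorem 1

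### Adding one symbol

We use the usual right-to-left construction of the BWT, on a wavelet matrix [CNO15].

Suppose that T[j..] has been processed, and let m = n−j. For 0 ≤ d ≤ ℓ, let O_d be the order of the indices i ∈ [j,n) by the key

(T[i] mod 2^d, T[i+1..]).

For d < ℓ, let W_d list bit d of the symbols T[i] in the order O_d, where bit 0 is the least significant. Three facts follow from the definition:

- O_0 lists the symbols in BWT order.
- O_ℓ is the order of the suffixes T[i..].
- O_{d+1} is the stable partition of O_d by the bits W_d, zeros first.

Let q count the suffixes of T[j..] that are smaller than it. Initially m = q = 0.

A *forward step* adds the index j−1. Its position in O_0 is p₀ = q. For d = 0,…,ℓ−1, insert bit d of T[j−1] into W_d at position p_d. Its position in the next order is then

$$p_{d+1}=\begin{cases}\#\text{zeros in }W_d[0..p_d)&\text{if the bit is }0,\\ \#\text{zeros in }W_d+\#\text{ones in }W_d[0..p_d)&\text{if the bit is }1.\end{cases}$$

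Finally set q = p_ℓ+1, where the 1 accounts for the empty suffix.

A *backward step* undoes this. It starts from p_ℓ = q−1. For d = ℓ−1,…,0, it recovers p_d from p_{d+1} by binary search on prefix counts, and removes that bit. It ends by setting q = p₀. Either kind of step holds only O(1) positions at a time.

### Adding half of the remaining symbols

First reverse the text. Call the d-th bits of the cells *plane d*. Between phases we maintain the following invariant: the first m bits of plane d are W_d, and each cell i ≥ m holds T[n−1−i].

A phase processes k = ⌈(n−m)/2⌉ symbols. Put N = m+k and κ = 8⌈log n⌉. Choose H = 0 if k < 2κ, and H = ⌊log(k/κ)⌋ otherwise. In both cases β = N/2^H satisfies β ≥ 8H and kβ ≤ 2κN.

If H > 0, two counter strings for Lemma 6 need fewer than 2^{H+2} ≤ k/2 ≤ n−N bits. If H = 0 they need none. So in each plane d we can designate two disjoint counter strings, τ_d and τ′_d, inside the cells [N,n). Their initial values are whatever the text has there.

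Reverse the cells [m,N), so that the next symbol to be processed comes last. Regard the first N bits of each plane as a list. It consists of W_d followed by the bits of the waiting symbols, so an insertion into W_d is exactly a Move.

Apply Lemma 4 once, to the concatenation of these ℓ lists. All further accesses to them in this phase go through that structure. A swap then costs Õ(1). By Lemma 6(c), so does a prefix count in a rearranged list.

A *pass* does the following with one counter string per plane. It encodes each list by Lemma 6(a), performs k forward steps or k backward steps, and decodes each list using the resulting counters. It takes Õ(N+kβ) = Õ(n) time.

The insertion positions depend only on the text, not on the counters. So a forward pass applies a fixed permutation V to the tuple of counter strings it uses. In each plane, V is the composition of the k maps U_p. A backward pass meets the same positions in reverse order and applies V⁻¹.

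We make three passes:

1. Forward, using τ.
2. Backward, using τ′. Whenever Move(p) is undone in plane d, also apply U_p⁻¹ to τ_d, by Lemma 6(b).
3. Forward, using τ′.

| After | Symbols processed | First counters | Second counters |
|---|---|---|---|
| start | m | τ | τ′ |
| pass 1 | N | Vτ | τ′ |
| pass 2 | m | τ | V⁻¹τ′ |
| pass 3 | N | τ | τ′ |

The batch has now been processed and the borrowed text is intact. Undoing the recoding of Lemma 4 restores the invariant, with N in place of m. There are O(log n) phases, so they take Õ(n) time in total.

### Producing L

It remains to put all planes in the order O_0. For d = ℓ−2,…,0, the planes above d are in the order O_{d+1}. We bring them to the order O_d by undoing the stable partition whose keys are W_d.

Consider an interval whose entries are stably partitioned. They have the form Z₁Z₂Y₁Y₂, where Z_i and Y_i are the entries with keys 0 and 1 that belong in the i-th half of the interval. Scanning W_d gives the four lengths. One rotation produces Z₁Y₁Z₂Y₂, in which each half is stably partitioned. Doing this level by level over dyadic intervals takes O(n log n) time for each d, with O(1) words. At the end the array holds L, and q is in a register.

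Every operation above has an in-place inverse of the same cost, and the phase boundaries depend only on n. Running the inverses in reverse order turns (L,q) into T. ∎

## 5. The lower bounds

**Model.** There are n input cells and at most S/log n further cells, where S ≥ log n. Each cell holds one indivisible item or is blank. All other memory forms a control state with at most 2^S values. Depending on this state, a step compares two cells, swaps them, or copies one into another. It then changes state, using the outcome if it made a comparison. Only comparisons are counted.

A BWT algorithm must end with L in the input cells and with q determined by its state. A comparison branching program with 2^S nodes is the special case that never moves an item.

We count comparisons between items of adjacent rank, as in [BFMUW87], and we use many time scales, as in [Yao94]. There are two new points. First, we lose only a factor 1−O(1/log n) per scale. Second, injectivity lets us handle a rewritable input. A related count of configurations appears in [CGMPS25].

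Let the items have distinct ranks 1,…,n. A *window* W is a sequence of consecutive comparisons, and it *touches* the items that occur in them. Let X_d(W) be the number of distinct pairs of items that

- are compared in W,
- are consecutive in sorted order among the items touched by W, and
- differ in rank by at most d.

If W is split into windows W₁ and W₂, then

$$X_d(W)\le X_d(W_1)+X_d(W_2), \tag{4}$$

because a pair counted for W is also counted for a part in which it is compared.

**Lemma 7.** Let 0 < η ≤ ½ and Λ > 0, and let t, d be positive integers with td ≤ ηn/2. Run a fixed comparison tree of depth at most t on a uniformly random permutation. Except with probability 2(n+2)²e^{−Λ}, its comparisons satisfy

$$X_{2d}\ge2(1-\eta)^3X_d-3\Lambda/\eta. \tag{5}$$

*Proof.* Condition on the path taken and on the relative order of the m ≤ 2t touched items. This event depends only on the relative order of those particular items. Their set of ranks is therefore a uniform m-subset of {1,…,n}.

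Add the endpoints 0 and n+1. The resulting m+1 gaps form a uniform sequence of positive integers with sum n+1. The conditioning fixes which gaps lie between compared pairs, and X_d counts those among them that have length at most d.

The same distribution arises from independent geometric variables with parameter ρ = (m+1)/(n+1), conditioned on having sum n+1. That condition has probability

$$\binom nm\rho^{m+1}(1-\rho)^{n-m}=\rho\,\Pr[\mathrm{Bin}(n+1,\rho)=m+1]\ge(n+2)^{-2},$$

since m+1 is a mode of this binomial distribution. So it suffices to bound the failure probability by 2e^{−Λ} for independent gaps.

An independent gap is at most d with probability θ ≤ ρd ≤ 2η. It is at most 2d with probability θ(2−θ) ≥ 2(1−η)θ. Hence E[X_{2d}] ≥ 2(1−η)E[X_d].

A sum X of independent indicators satisfies E[e^{±ηX}] ≤ exp((±η+η²)E[X]). By Markov's inequality, each of

$$X_d\le(1+\eta)E[X_d]+\Lambda/\eta,\qquad X_{2d}\ge(1-\eta)E[X_{2d}]-\Lambda/\eta$$

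fails with probability at most e^{−Λ}. Together they imply (5). ∎

**Proposition 8.** Suppose that an algorithm in this model has the following properties on inputs that are permutations of 1,…,n.

1. Every item is present in some cell at all times.
2. Different inputs never reach the same configuration (control state and cell contents).
3. Every two items of adjacent rank are compared.

Then it makes Ω(n²/(S log³ n)) comparisons on all but a 1/n fraction of these inputs.

*Proof.* Property 3 forces n−1 comparisons, so we may assume that S ≤ n and that n is large. Put η = 1/log n and Λ = 12S. Choose J with 2^J ≤ ηn/2 < 2^{J+1}.

For 0 ≤ j ≤ J, cut the computation into *level-j windows* of 2^{J−j} comparisons each, the last possibly shorter. Call a window of level j < J *bad* if it violates (5) with d = 2^j.

**Most inputs have no bad window.** The *shape* of a configuration records the control state, which cells are blank, and which cells hold equal items. By property 1, a configuration is a shape together with one of n! assignments of ranks to its items.

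Suppose there are k ≤ S/log n extra cells. A shape is specified by the state, the k cells that are not the first occurrence of an item, and the contents of those cells. So there are at most

2^S (n+k)^k (n+1)^k ≤ 2^{5S}

shapes.

From a fixed shape, the next 2^{J−j} comparisons form a fixed comparison tree. By Lemma 7, at most 2^{5S}·2(n+2)²e^{−Λ}·n! configurations start a bad level-j window. By property 2, this also bounds the number of inputs whose level-j window at a given time is bad.

At most 2n² windows of levels below J start within the first n² comparisons. The fraction of inputs for which any of them is bad is therefore at most

4n²(n+2)²·2^{5S}e^{−12S} ≤ 1/n.

**The remaining inputs are slow.** Fix such an input and let Γ be its number of comparisons. We may assume Γ ≤ n², so no window is bad. Since Γ ≥ n−1 ≥ 2^J, level j has at most 2Γ/2^{J−j} windows. Define

$$Z_j=2^{-j}\sum_{W\text{ of level }j}X_{2^j}(W).$$

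Property 3 gives Z₀ ≥ n−1, and trivially Z_J ≤ Γ/2^J. By (4) and then (5),

$$Z_{j+1}\ge2^{-j-1}\sum_{W\text{ of level }j}X_{2^{j+1}}(W)\ge(1-\eta)^3Z_j-\frac{3\Gamma\Lambda}{\eta2^J}.$$

Since J ≤ 1/η, we have (1−η)^{3J} ≥ 1/64. Iterating the last inequality gives

$$\frac{n-1}{64}\le\frac{\Gamma}{2^J}\Big(1+\frac{3J\Lambda}{\eta}\Big).$$

Now 2^J > n/(4 log n) and JΛ/η = O(S log² n). Hence Γ = Ω(n²/(S log³ n)). ∎

*Proof of Theorem 2.* Property 1 holds because every item occurs in L. Property 2 holds because a configuration determines the output, and the output determines the input.

For property 3, suppose that two items of adjacent rank are never compared. Exchanging their values changes no comparison outcome. The algorithm then reports the same q, and fills each output cell from the same input position as before. These data determine the order of the suffixes. But that order has changed, since all symbols are distinct. This is a contradiction, so Proposition 8 applies. ∎

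*Proof of Theorem 3.* The input is read-only, so properties 1 and 2 hold. If two items of adjacent rank were never compared, we could make them equal without changing the computation, and the answer would be wrong. So property 3 holds. In particular the program has at least n nodes, so S ≥ log n, and Proposition 8 applies. ∎

## References

- [BCKLS14] H. Buhrman, R. Cleve, M. Koucký, B. Loff, F. Speelman. Computing with a full memory: catalytic space. STOC 2014.
- [BFMUW87] A. Borodin, F. Fich, F. Meyer auf der Heide, E. Upfal, A. Wigderson. A time-space tradeoff for element distinctness. SIAM J. Comput. 16, 1987.
- [BS80] J. Bentley, J. Saxe. Decomposable searching problems I: static-to-dynamic transformation. J. Algorithms 1, 1980.
- [BW94] M. Burrows, D. Wheeler. A block-sorting lossless data compression algorithm. DEC SRC Report 124, 1994.
- [CGKL15] M. Crochemore, R. Grossi, J. Kärkkäinen, G. Landau. Computing the Burrows–Wheeler transform in place and in small space. J. Discrete Algorithms 32, 2015. Preliminary version in CPM 2013.
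- [CGMPS25] J. Cook, S. Ghentiyala, I. Mertz, E. Pyne, N. Sheffield. The structure of in-place space-bounded computation. arXiv:2510.12005.
- [CNO15] F. Claude, G. Navarro, A. Ordóñez. The wavelet matrix. Information Systems 47, 2015.
- [GK99] M. Goodrich, J. Kloss. Tiered vectors: efficient dynamic arrays for rank-based sequences. WADS 1999.
- [KHHS20] D. Köppl, D. Hashimoto, D. Hendrian, A. Shinohara. In-place bijective Burrows–Wheeler transforms. CPM 2020.
- [KI26] D. Köppl, T. I. Revisiting (bijective) Burrows–Wheeler transform space–time trade-off constructions. arXiv:2611.02969.
- [KLZ25] W. Kuszmaul, J. Liang, R. Zhou. Succinct dynamic rank/select: bypassing the tree-structure bottleneck. arXiv:2510.19175.
- [LLYZ23] T. Li, J. Liang, H. Yu, R. Zhou. Dynamic "Succincter". FOCS 2023.
- [MNV15] J. I. Munro, Y. Nekrich, J. S. Vitter. Dynamic data structures for document collections and graphs. arXiv:1503.05977.
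- [MSW26] A. Morrison Orozco, N. Sheffield, R. Williams. Computing faster with a full memory: catalytic algorithms break time-space lower bounds. arXiv:2610.24377.
- [Păt08] M. Pătraşcu. Succincter. FOCS 2008.
- [PR98] J. Pagter, T. Rauhe. Optimal time-space trade-offs for sorting. FOCS 1998.
- [Yao94] A. C.-C. Yao. Near-optimal time-space tradeoff for element distinctness. SIAM J. Comput. 23, 1994. Preliminary version in FOCS 1988.
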